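\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{titlesec}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\titleformat*{\subsection}{\itshape\mdseries}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\OO}{\mathscr O}
\newcommand{\FF}{\mathscr F}
\newcommand{\TT}{\mathscr T}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathbf D}
\newcommand{\hb}{[\![\hbar]\!]}
\newcommand{\tb}{[\![t]\!]}
\DeclareMathOperator{\Ext}{Ext}
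\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\title{Self-extensions of complexes on Calabi--Yau and holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety with $c_1(X)=0$, and let $E$ be a non-zero object of its derived category with $\Ext^{-1}(E,E)=0$. We prove the sharp bound $\dim\Ext^2(E,E)\ge h^{0,2}(X)$. The proof uses deformation quantisation and extends to non-compact Poisson varieties. It follows that in dimension at least three there are no spherical objects on quasi-projective symplectic varieties, nor on compact K\"ahler manifolds with trivial canonical bundle and a non-zero holomorphic $2$-form.
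\end{abstract}

\subsection{Introduction.}

Let $X$ be a smooth projective variety over $\C$ and let $E$ be an object of the bounded derived category $\D(X)$ of coherent sheaves. If $E$ has non-zero rank, the trace makes $H^p(X,\OO_X)$ a direct summand of $\Ext^p(E,E)$. For objects of rank zero the trace says nothing, and $\Ext^p(E,E)$ can be smaller. For example, a $(-1)$-curve on any surface has no higher self-extensions. We show that in degree two this cannot happen when the first Chern class of $X$ vanishes.

\begin{theorem}\label{thmA}
Let $X$ be a smooth projective variety with $c_1(X)=0$ in $H^2(X,\mathbf R)$, and let $E\in\D(X)$ be non-zero. If $\Ext^{-1}(E,E)=0$, or if $\ch(E)\neq0$, then
\[
\dim\Ext^2(E,E)\ \ge\ h^{0,2}(X).
\]
\end{theorem}

Equality holds for line bundles. In the symplectic case the variety need not be compact, so the next statement applies to quasi-projective symplectic resolutions, to smooth quiver varieties and to moduli spaces of stable Higgs bundles.

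\begin{theorem}\label{thmB}
Let $X$ be a smooth quasi-projective variety of positive dimension with an algebraic symplectic form. Let $E\in\D(X)$ be a non-zero object with proper support and $\Ext^{-1}(E,E)=0$. Then $\Ext^2(E,E)\ne0$.
\end{theorem}

Suppose that $X$ has dimension $n$ and trivial canonical bundle. An object $E$ with compact support is \emph{spherical} if $\Ext^*(E,E)\cong H^*(S^n,\C)$. Such an object defines an autoequivalence of $\D(X)$, see \cite{ST}. Huybrechts and Thomas \cite{HT} predicted that there are none on manifolds with holonomy $\mathrm{Sp}(m)$, $m\ge2$. We find that a single holomorphic $2$-form, of any rank, is enough to exclude them.

\begin{theorem}\label{thmC}\leavevmode
\begin{enumerate}
\item Let $X$ be a compact K\"ahler manifold of dimension $n\ge3$ with trivial canonical bundle. If $X$ carries a spherical object, then $h^{0,1}(X)=h^{0,2}(X)=0$. In particular $X$ is projective. For $n\le5$, the manifold $X$ carries a spherical object if and only if $\OO_X$ is spherical.
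\item There are no spherical objects on a holomorphic symplectic manifold of dimension at least four which is compact K\"ahler, or which is quasi-projective with an algebraic symplectic form.
\end{enumerate}
\end{theorem}

All three results come from one statement about Poisson structures. We write $[\ ,\ ]$ for the Schouten bracket and $\langle\ ,\ \rangle$ for the pairing of polyvector fields with forms.

\begin{theorem}\label{thmD}
Let $X$ be a smooth quasi-projective variety. Let $\pi_1,\dots,\pi_h\in H^0(X,\wedge^2\TT_X)$ and $\sigma_1,\dots,\sigma_h\in H^0(X,\Omega^2_X)$ satisfy
\[
[\pi_i,\pi_j]=0,\qquad \langle\pi_i,\sigma_j\rangle=\delta_{ij}\qquad\text{for all } i,j.
\]
Let $E\in\D(X)$ be a non-zero object with proper support. Assume either that $\Ext^{-1}(E,E)=0$, or that $E$ has non-zero class in the Grothendieck group of coherent sheaves supported on $\operatorname{Supp}E$. Then $\dim\Ext^2(E,E)\ge h$.
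\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Some hypothesis on $E$ is needed. Let $X$ be irreducible hyperk\"ahler of dimension $n\ge4$, and let $E$ be the cone of a non-zero map $\OO_X[-2]\to\OO_X$. Then $\Ext^p(E,E)$ is non-zero exactly for $p=-1,0,n,n+1$.
\item The inequality $\dim\Ext^p(E,E)\ge h^{0,p}(X)$ holds in other degrees too. For projective $X$ with trivial canonical bundle, Corollary~\ref{degrees} proves it for all $p$ if $E$ is a sheaf. It also proves it for $p\le2$ and $p\ge n-2$ if $E$ is simple and has no negative self-extensions. We do not know whether it holds for such complexes when $3\le p\le n-3$.
\end{enumerate}
\end{remark}

\subsection{Method of proof.}

The bivector $\sum t_i\pi_i$ can be quantised, which gives a non-commutative deformation of $X$ with $h$ parameters. Let $L$ be a very ample line bundle and $F$ a non-zero sheaf with proper support. A trace computation shows that for large $m$ the sheaf $F\otimes L^m$ is obstructed in every direction of this deformation. The computation rests on the positivity of the degree of $F$, so it does not apply to a complex, whose cohomology sheaves contribute with alternating signs.

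Suppose that $\dim\Ext^2(E,E)<h$. By counting equations we find, for every $m$, a formal arc in the parameter space along which $E\otimes L^m$ deforms. Its cohomology sheaves need not deform. However, the last page of the Bockstein spectral sequence of the deformation does, and our hypotheses ensure that this page is non-zero. It has the form $F_m\otimes L^m$, where $F_m$ arises from the cohomology of $E$ by repeatedly taking the homology of a square-zero endomorphism.

We prove that all sheaves arising in this way from a fixed sheaf form a bounded family. Hence one value of $m$ is large enough for all of them, and this is a contradiction. Non-projective K\"ahler manifolds are handled at the end, by deforming the object to a nearby projective manifold.

\subsection{Context.}

The closest earlier result is due to Beckmann \cite[Appendix~A]{Bec}. He showed that the Mukai vector of a spherical object on a hyperk\"ahler manifold of dimension at least four is annihilated by the Looijenga--Lunts--Verbitsky algebra. He deduced that there are no such objects on manifolds of type $\mathrm{K3}^{[m]}$, $m\ge2$, or $\mathrm{OG10}$. That argument depends on the cohomology of these particular manifolds, whereas Theorem~\ref{thmD} uses no information about the cohomology of $X$.

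The bound for objects of non-zero rank underlies Abuaf's homological units \cite{Abu}. Theorem~\ref{thmA} describes $h^{0,2}(X)$ in terms of the triangulated category $\D(X)$ alone, as the least dimension of $\Ext^2(E,E)$ for non-zero $E$ with $\Ext^{-1}(E,E)=0$. For a Hodge-theoretic approach to the derived invariance of this number, see \cite{Abu2}.

Several of the ideas we use have precedents. Huybrechts, Macr\`i and Stellari \cite{HMS} study generic twisted and non-algebraic K3 surfaces, which have very few spherical objects. Ritter \cite{Rit} restricts exact Lagrangians by means of a deformation which kills symplectic cohomology. Huybrechts and Nieper-Wisskirchen \cite{HN} exploit the fact that bivector fields obstruct point sheaves. Mladenov \cite{Mla} obtains lower bounds for $\Ext$ groups of half-canonical bundles on Lagrangians from quantisation. Our trace is built from the semiregularity map of Buchweitz and Flenner \cite{BF}, and the passage from sheaves to modules over a single algebra follows Gerstenhaber and Schack \cite{GS}. The one deep input to Theorem~\ref{thmD} is the quantisation theorem of Kontsevich \cite{Kon} and Yekutieli \cite{Yek}.

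\subsection{Plan of paper.}

In \S\ref{sec1} we define the trace, determine its growth under twisting, and prove the boundedness statement. In \S\ref{sec2} we set up the quantisation and show how a complex with small $\Ext^2$ produces a sheaf that deforms. The theorems above are proved in \S\ref{sec3}.

\subsection{Conventions.}

Varieties and manifolds are complex and connected. Until \S\ref{kahler}, $X$ is a smooth quasi-projective variety of dimension $n$, with canonical bundle $K_X$ and a fixed very ample line bundle $L$. For a compact complex manifold, $\D(X)$ denotes the bounded derived category of $\OO_X$-modules with coherent cohomology. Modules are left modules, and tensor products of vector spaces and algebras are over $\C$.

\section{Traces and bounded families}\label{sec1}

This section involves only ordinary coherent sheaves. Its outcome is Corollary~\ref{uniform}, which gives a twist that works for a whole class of sheaves at once.

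\subsection{Natural classes.}

Let $T=\Spec B$ be an affine scheme of finite type over $\C$. By a \emph{family} over $T$ we mean a coherent sheaf $\FF$ on $X\times T$ which is flat over $T$ and supported on $Z\times T$, for some closed subset $Z\subset X$ proper over $\C$. Such a sheaf is a perfect complex. It has a relative Atiyah class $\At_\FF\in\Ext^1(\FF,\FF\otimes\Omega^1_X)$, with powers $\At_\FF^p\in\Ext^p(\FF,\FF\otimes\Omega^p_X)$.

For a closed point $x$, the Koszul resolution identifies the algebra $\Ext^*(\OO_x,\OO_x)$ with $\wedge^*T_xX$. If $z_j$ are local coordinates and $\xi_j$ is the basis of $T_xX$ dual to the $dz_j$, then
\begin{equation}\label{atpoint}
\At^p_{\OO_x}=\pm\,p!\sum_{|J|=p}\xi_J\otimes dz_J .
\end{equation}
Here and below, the signs $\pm$ depend only on $n$ and the degrees involved.

\begin{definition}
A \emph{natural class} $\eta$ of degree $p$ assigns to every family $\FF$ an element $\eta_\FF\in\Ext^p(\FF,\FF)$, compatibly with isomorphisms, direct sums and base change. Its \emph{symbol} is the function $x\mapsto\eta(x):=\eta_{\OO_x}\in\wedge^pT_xX$.
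\end{definition}

\begin{example}\label{polyvector}
Let $\pi\in H^0(X,\wedge^p\TT_X)$. Contracting $\pi$ with $\pm\At_\FF^p/p!$ gives a natural class, whose symbol is $\pi$ by \eqref{atpoint}.
\end{example}

Since $R\mathscr{H}\!om(\FF,\FF)$ is supported on $Z\times T$, we have $B$-linear maps
\[
\Ext^n(\FF,\FF\otimes K_X)\xrightarrow{\ \tr\ }H^n_{Z\times T}(X\times T,K_X\otimes B)=H^n_Z(X,K_X)\otimes B\xrightarrow{\ \int\ }B .
\]
The second is induced by $H^n_Z(X,K_X)\to H^n(\overline X,K_{\overline X})=\C$, where $\overline X$ is a fixed smooth compactification. For a natural class $\eta$ of degree $p$ and a form $\sigma\in H^0(X,\Omega_X^p)$, put
\[
\lambda_{\eta,\sigma}(\FF)=\int\tr\big(\sigma\wedge\At_\FF^{n-p}\circ\,\eta_\FF\big)\ \in B .
\]
This element does not depend on $Z$. It commutes with base change and is additive on direct sums.

\begin{lemma}\label{lambda}
Let $Z\subset X$ be a projective closed subscheme, and write $\lambda=\lambda_{\eta,\sigma}$.
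\begin{enumerate}
\item If $\FF$ is a flat family of coherent $\OO_Z$-modules over a connected scheme $T$ of finite type, then $\lambda(\FF_s)$ is independent of $s\in T(\C)$.
\item The function $\lambda$ is additive on short exact sequences of coherent $\OO_Z$-modules.
\item For every closed point $x$ we have $\lambda(\OO_x)=\pm(n-p)!\,\langle\eta(x),\sigma(x)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two closed points of $T$ are joined by a chain of images of smooth connected curves, so in part 1 we may assume that $T$ is such a curve. Let $\overline T$ be its smooth completion. Extend $\FF$ to a coherent sheaf on $Z\times\overline T$ and divide by the sections supported on the added fibres. The result is flat over $\overline T$. By compatibility with base change, $s\mapsto\lambda(\FF_s)$ is a regular function on $\overline T$, so it is constant.

Scaling the class of an extension gives a flat family over $\mathbf A^1$ joining it to the split extension. Thus part 2 follows from part 1.

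By local duality, $\int\tr$ is, up to a universal sign, the natural pairing on
\[
\Ext^n(\OO_x,\OO_x\otimes K_X)=\wedge^nT_xX\otimes\wedge^nT_x^*X.
\]
Hence \eqref{atpoint} gives
\[
\lambda(\OO_x)=\pm(n-p)!\sum_{|J|=n-p}\big\langle\xi_J\wedge\eta(x),\,dz_J\wedge\sigma(x)\big\rangle=\pm(n-p)!\,\langle\eta(x),\sigma(x)\rangle. \qedhere
\]
\end{proof}

\subsection{Twisting by an ample line bundle.}

For the rest of this section, fix natural classes $\eta_1,\dots,\eta_h$ of degree $p$ and $p$-forms $\sigma_1,\dots,\sigma_h$ such that $\langle\eta_i(x),\sigma_j(x)\rangle=\delta_{ij}$ for all $x$. For a coherent sheaf $F$ with proper support, consider the $h\times h$ matrix
\[
\Lambda_F(m)=\big(\lambda_{\eta_i,\sigma_j}(F\otimes L^m)\big)_{i,j},\qquad m\in\mathbf Z .
\]

\begin{proposition}\label{growth}
Suppose that $F\ne0$, and let $e\,m^d/d!$ be the leading term of its Hilbert polynomial. Then $\Lambda_F(m)$ is a polynomial in $m$ with leading term
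\[
\pm(n-p)!\;\frac{e\,m^d}{d!}\cdot\mathrm{Id}.
\]
In particular, $\Lambda_F(m)$ is invertible for all sufficiently large $m$.
\end{proposition}

\begin{proof}
We use induction on $d$. If $d=0$, then $F\otimes L^m$ is an iterated extension of $e$ point sheaves, and parts 2 and 3 of Lemma~\ref{lambda} apply. If $d>0$, choose a section of $L$ which vanishes at no associated point of $F$. It gives an exact sequence
\[
0\to F\otimes L^{-1}\to F\to F'\to0,
\]
and the Hilbert polynomial of $F'$ has leading term $e\,m^{d-1}/(d-1)!$. By additivity, $\Lambda_F(m)-\Lambda_F(m-1)=\Lambda_{F'}(m)$ for all $m$, and the claim follows.
\end{proof}

\subsection{Descendants of a sheaf.}

\begin{definition}
A coherent sheaf $F$ is a \emph{descendant} of a coherent sheaf $G$ if there is a finite sequence $G=G_0,G_1,\dots,G_r=F$, with $r\ge0$, in which $G_{j+1}\cong\ker d_j/\im d_j$ for some $d_j\in\End(G_j)$ with $d_j^2=0$.
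\end{definition}

\begin{proposition}\label{bounded}
Let $G$ be a coherent sheaf on a projective scheme $Z$. There are a scheme $T$ of finite type over $\C$ and a flat family of coherent $\OO_Z$-modules over $T$ which has every descendant of $G$ among its fibres.
\end{proposition}

\begin{proof}
Steps with $d_j=0$ can be omitted. We construct schemes of finite type and morphisms
\[
\cdots\to T_2\to T_1\to T_0=\Spec\C,
\]
together with flat families $\mathscr G_j$ over $T_j$, starting from $\mathscr G_0=G$. They will have the following property. The points of $T_{j+1}(\C)$ over $s\in T_j(\C)$ are the non-zero square-zero endomorphisms $d$ of $\mathscr G_{j,s}$, and the fibre of $\mathscr G_{j+1}$ at such a point is $\ker d/\im d$.

The functor of endomorphisms of $\mathscr G_j$ is represented by a $T_j$-scheme of finite type \cite[7.7.8--7.7.9]{EGA}. Take the locally closed subscheme on which the universal endomorphism $d$ has square zero and is non-zero. Let $T_{j+1}$ be the disjoint union of the strata of its flattening stratification for $\coker d$. Over $T_{j+1}$ the sheaves $\coker d$, $\im d$ and $\ker d$ are flat and commute with base change. The same then holds for $\mathscr G_{j+1}=\ker d/\im d$, because it is the kernel of the surjection $\coker d\to\im d$.

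It remains to show that $T_j$ is empty for large $j$, for then we may take $T=\coprod_jT_j$. We use the fact that a decreasing sequence of non-empty constructible sets of complex points has non-empty intersection. Indeed, the closures of the sets stabilise, from then on each set contains a dense open subset of the common closure, and Baire's theorem applies.

Suppose that no $T_j$ is empty. Call a point $s\in T_j(\C)$ persistent if it lies in the image of $T_l(\C)$ for all $l\ge j$. The point $T_0$ is persistent. If $s\in T_j(\C)$ is persistent, the images of the $T_l(\C)$, $l>j$, cut out a decreasing sequence of non-empty constructible sets in the fibre of $T_{j+1}$ over $s$. This fibre therefore contains a persistent point. We obtain an infinite sequence $G=G_0,G_1,\dots$ with $G_{j+1}=\ker d_j/\im d_j$ and every $d_j\neq0$. Each $G_j$ is a subquotient $G_j'/G_j''$ of $G$, and $G''_{j+1}/G''_j=\im d_j$. So the $G_j''$ form a strictly increasing chain of subsheaves of $G$, which is impossible.
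\end{proof}

\begin{corollary}\label{uniform}
Let $G$ be a coherent sheaf on $X$ with proper support. There is an integer $m$ such that $\Lambda_F(m)$ is invertible for every non-zero descendant $F$ of $G$.
\end{corollary}

\begin{proof}
The sheaf $G$ is a module over a projective closed subscheme $Z\subset X$. By part 1 of Lemma~\ref{lambda}, the polynomial $\Lambda_F$ is the same for all fibres $F$ over a connected component of the scheme $T$ of Proposition~\ref{bounded}. Thus only finitely many polynomials occur, and we conclude by Proposition~\ref{growth}.
\end{proof}

\section{Quantisation}\label{sec2}

We regard sheaves on $X$ as modules over one noetherian algebra $A$. A quantisation of $X$ then becomes an ordinary formal deformation of $A$, and a complex can be deformed by lifting the matrices of its differential. Throughout this section $\pi_1,\dots,\pi_h$ are bivector fields with $[\pi_i,\pi_j]=0$ for all $i,j$. We write $R=\C[\![t_1,\dots,t_h]\!]=\C\tb$, with maximal ideal $\m$.

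\subsection{The algebra of a covering.}

Fix a finite covering $\mathfrak U$ of $X$ by non-empty affine open sets which is closed under intersections. Put
\[
A=\bigoplus_{V\subseteq U}\OO(V)\,e_{VU},\qquad (f e_{WV})(f' e_{VU})=f\cdot f'|_W\;e_{WU},
\]
where $U,V,W\in\mathfrak U$, and products whose inner indices differ are zero. We identify $\OO(U)$ with $\OO(U)e_{UU}$. An $A$-module $M$ is the same as a presheaf of $\OO$-modules on the poset $\mathfrak U$, with $M(U)=e_{UU}M$.

For $T=\Spec B$ of finite type, $A\otimes B$ is the corresponding algebra of the covering $\{U\times T\}$. Call an $A\otimes B$-module \emph{cartesian} if $\OO(V)\otimes_{\OO(U)}M(U)\to M(V)$ is bijective whenever $V\subseteq U$. Taking sections identifies the quasi-coherent sheaves on $X\times T$ with the cartesian modules. This functor is exact and commutes with base change in $T$.

\begin{lemma}\label{algebra}\leavevmode
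\begin{enumerate}
\item The algebra $A\otimes B$ is left noetherian. A module $M$ is finitely generated if and only if each $M(U)$ is finitely generated over $\OO(U\times T)$.
\item Cartesian modules are closed under kernels, cokernels and extensions.
\item The functor from $\D(X\times T)$ to the derived category of $A\otimes B$-modules is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $(A\otimes B)e_{UU}$ has component $\OO(V\times T)$ at $V\subseteq U$, and zero elsewhere. A submodule is determined by its finitely many components, so part 1 follows. Part 2 holds because $\OO(V)$ is flat over $\OO(U)$.

For part 3 it suffices to show that injective quasi-coherent sheaves are injective as modules. Such a sheaf is a direct sum of sheaves $J(y)$, where $y$ is a point of the scheme $X\times T$, see \cite[II.7]{Har}. The sections of $J(y)$ over an open set containing $y$ form the injective hull $J$ of the residue field of $y$, and over other open sets they vanish. Let $U$ be the smallest member of $\mathfrak U$ with $y\in U\times T$. Then
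\[
\Hom_{A\otimes B}(M,J(y))=\Hom_{\OO(U\times T)}(M(U),J)
\]
for every module $M$, and this is exact in $M$. Direct sums of injective modules are injective by part 1.
\end{proof}

Let $c\colon A\otimes A\to A$ be a Hochschild $2$-cocycle, and let $\FF$ be a family over $T=\Spec B$, viewed as an $A\otimes B$-module. The bar complex $(A^{\otimes(q+1)}\otimes\FF)_{q\ge0}$ is a resolution of $\FF$ by $B$-flat $A\otimes B$-modules. The formula
\begin{equation}\label{bar}
a_0\otimes a_1\otimes a_2\otimes v\longmapsto a_0\,c(a_1,a_2)\,v
\end{equation}
defines a chain map from it to $\FF[2]$. By Lemma~\ref{algebra} we get an element $c_\FF\in\Ext^2_{X\times T}(\FF,\FF)$. The construction commutes with isomorphisms, direct sums and base change. Hence $c$ defines a natural class of degree two, which depends linearly on $c$.

\subsection{Quantising the algebra.}

The next statement combines the Twisted Quantization, Decomposition and Geometrization theorems stated in the introduction of \cite{Yek}, applied to the Poisson bracket $\sum t_i\pi_i$ on $\OO_X\tb$.

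\begin{theorem}[Kontsevich \cite{Kon}, Yekutieli \cite{Yek}]\label{yekutieli}
There exist the following data, for $U,V,W\in\mathfrak U$:
\begin{enumerate}
\item sheaves of $R$-algebras $\mathscr A_U=(\OO_U\tb,\star)$, where $\star$ is a star product such that, for functions $f,f'$,
\[
f\star f'-f'\star f\equiv\textstyle\sum_it_i\,\pi_i(df,df')\pmod{\m^2};
\]
\item isomorphisms $g_{UV}\colon\mathscr A_U\to\mathscr A_V$ over $U\cap V$, congruent to the identity modulo $\m$;
\item sections $a_{UVW}$ of $1+\m\mathscr A_U$ over $U\cap V\cap W$.
\end{enumerate}
On triple and quadruple intersections they satisfy
\[
g_{UW}^{-1}\,g_{VW}\,g_{UV}=\operatorname{Ad}(a_{UVW}),\qquad
a_{UWW'}\star a_{UVW}=a_{UVW'}\star g_{UV}^{-1}(a_{VWW'}).
\]
\end{theorem}

We only use these data for strictly decreasing chains of open sets. We set $g_{UU}=\mathrm{id}$, and $a_{UVW}=1$ if two consecutive indices agree. Define a product on $A\tb=\bigoplus_{V\subseteq U}\mathscr A_V(V)e_{VU}$ by
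\[
(f e_{WV})*(f'e_{VU})=f\star g_{VW}(f')\star g_{UW}(a_{UVW})\;e_{WU}.
\]
The two identities in Theorem~\ref{yekutieli} say that this product is associative. We denote the resulting $R$-algebra by $A_R$. For $a,b\in A$ we can write
\[
a*b\equiv ab+\sum_it_i\,c_i(a,b)\pmod{\m^2},
\]
and the $c_i$ are Hochschild $2$-cocycles.

\begin{lemma}\label{symbol}
The natural class defined by $c_i$ has symbol $\pm\pi_i$.
\end{lemma}

\begin{proof}
Let $x\in U\in\mathfrak U$. The exact functor $M\mapsto M(U)$ corresponds to restriction to $U$, and induces an isomorphism on $\Ext^2(\OO_x,\OO_x)$. The bar resolution of $\OO_x(U)=\C$ over $\OO(U)$ is a subcomplex of the $U$-component of the bar resolution of $\OO_x$ over $A$. Hence $(c_i)_{\OO_x}$ is represented over $\OO(U)$ by the cocycle $(f,f')\mapsto c_i(f,f')(x)$. Up to sign, the isomorphism $\Ext^2_{\OO(U)}(\C,\C)\cong\wedge^2T_xX$ sends a cocycle to its antisymmetrisation. Here this is $\pi_i(x)$, by part 1 of Theorem~\ref{yekutieli}.
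\end{proof}

\subsection{Deforming a complex along an arc.}

An \emph{arc} is a local homomorphism of $\C$-algebras $\gamma\colon R\to\C\hb$ with $\gamma(\m)\ne0$. We can write
\[
\gamma(t_i)=u_i\hbar^k+O(\hbar^{k+1}),\qquad k\ge1,\quad u=(u_1,\dots,u_h)\ne0 .
\]
We call $k$ the \emph{order} and $u$ the \emph{direction} of the arc, and put $c^u=\sum u_ic_i$. Substituting $\gamma(t_i)$ for $t_i$ in the product of $A_R$ gives an algebra $A_\gamma=(A\hb,*)$. Since $2k\ge k+1$, its product satisfies
\begin{equation}\label{arcproduct}
a*b\equiv ab+\hbar^kc^u(a,b)\pmod{\hbar^{k+1}}.
\end{equation}
The algebra $A_\gamma$ is $\hbar$-adically complete, and $A_\gamma/\hbar=A$ is left noetherian. So $A_\gamma$ is left noetherian, and $\hbar$ lies in its Jacobson radical.

\begin{proposition}\label{arc}
Let $E\in\D(X)$ satisfy $\dim\Ext^2(E,E)<h$. Then there are an arc $\gamma$ and a bounded above complex $P_\gamma$ of finitely generated free $A_\gamma$-modules such that $P_\gamma/\hbar P_\gamma$ is quasi-isomorphic to $E$.
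\end{proposition}

\begin{proof}
We follow the usual construction of a Kuranishi family. Choose a bounded above complex $(P,d)$ of finitely generated free $A$-modules which is quasi-isomorphic to $E$. Let $\g^q=\prod_i\Hom_A(P^i,P^{i+q})$, with differential $\partial=[d,-]$. By Lemma~\ref{algebra} its cohomology is $\Ext^*(E,E)$. Choose decompositions of vector spaces
\[
\g^q=\partial\g^{q-1}\oplus H^q\oplus C^q,
\]
where the first two summands make up $\ker\partial$. Then $\partial$ maps $C^q$ isomorphically onto $\partial\g^q$.

Lift each $P^i$ to a free $A_R$-module with the same basis. The maps of degree $q$ between the lifts form the space $\g^q\tb$. Their composition, which we write as $*$, reduces to that of $\g$ modulo $\m$. For $b=\sum_{\alpha\ne0}b_\alpha t^\alpha$ with $b_\alpha\in C^1$, put
\[
D=d+b,\qquad\Omega=D*D .
\]
The coefficient of $t^\alpha$ in $\Omega$ is $\partial b_\alpha$ plus an expression in $d$ and the $b_\beta$ with $|\beta|<|\alpha|$. We can therefore choose the $b_\alpha$ inductively so that all coefficients of $\Omega$ lie in $H^2\oplus C^2$.

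The component of $\Omega$ in $H^2\tb$ is given by $\dim H^2<h$ power series in $\m$. The quotient of $R$ by these series has positive dimension, so it has a quotient which is a one-dimensional complete local domain. The normalisation of that domain is $\C\hb$. This gives an arc $\gamma$ on which the series vanish.

After substitution, $\Omega_\gamma=D_\gamma*D_\gamma$ has all its coefficients in $C^2$. We also have $D_\gamma*\Omega_\gamma=\Omega_\gamma*D_\gamma$. If $\Omega_\gamma$ were non-zero, this identity would show that its lowest non-zero coefficient is killed by $\partial$. But $\partial$ is injective on $C^2$. Thus $\Omega_\gamma=0$, and $D_\gamma$ is the required differential.
\end{proof}

\subsection{From complexes to sheaves.}

\begin{proposition}\label{bockstein}
Let $E$ satisfy the hypotheses of Theorem~\ref{thmD}, and let $P_\gamma$ be a bounded above complex of finitely generated free $A_\gamma$-modules with $P_\gamma/\hbar P_\gamma\simeq E$. Then there is a finitely generated $A_\gamma$-module $N$ without $\hbar$-torsion such that $N/\hbar N$ is a non-zero descendant of the sheaf $\bigoplus_i\mathscr H^i(E)$.
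\end{proposition}

\begin{proof}
Write $P=P_\gamma/\hbar P_\gamma$ and $M=\bigoplus_iH^i(P_\gamma)$. Each $H^i(P_\gamma)$ is finitely generated, and its reduction modulo $\hbar$ embeds in $H^i(P)$. By Nakayama's lemma only finitely many of them are non-zero, so $M$ is finitely generated. Let $N$ be its quotient by the $\hbar$-power torsion.

The sequence $0\to P_\gamma\xrightarrow{\hbar}P_\gamma\to P\to0$ gives the Bockstein exact couple. Its pages $G_r$ begin with $G_0=H^*(P)=\bigoplus_i\mathscr H^i(E)$, and $G_{r+1}$ is the homology of $G_r$ for an $A$-linear differential of degree one. By Lemma~\ref{algebra} and induction, every $G_r$ is a coherent sheaf and a descendant of $G_0$. The $r$-th derived couple gives an exact sequence
\[
0\to\hbar^rM/\hbar^{r+1}M\to G_r\to\ker\big(\hbar\colon\hbar^rM\to\hbar^rM\big)\to0 .
\]
For large $r$ the torsion of $M$ is killed by $\hbar^r$. Then $\hbar^rM\cong N$, and so $G_r\cong N/\hbar N$.

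By Nakayama's lemma it remains to show that $N\ne0$. The alternating sum of the classes of the graded pieces of $G_r$ is independent of $r$ and equals the class of $E$. This settles the case in which that class is non-zero.

Assume instead that $\Ext^{-1}(E,E)=0$, and suppose that $N=0$. Then $P_\gamma$ has finitely many non-zero cohomology modules, each killed by a power of $\hbar$. Using truncations, we see that a power of $\hbar$ kills the identity of $P_\gamma$ in the derived category, that is, in $H^0(\End^\bullet P_\gamma)$. On the other hand, $\End^\bullet P_\gamma$ has no $\hbar$-torsion and reduces to $\End^\bullet P$ modulo $\hbar$. So there is an exact sequence
\[
0=\Ext^{-1}(E,E)\to H^0(\End^\bullet P_\gamma)\xrightarrow{\ \hbar\ }H^0(\End^\bullet P_\gamma).
\]
It follows that the identity of $P_\gamma$ is null-homotopic. Hence $E=0$, a contradiction.
\end{proof}

If the arc has order $k>1$, the existence of $N$ does not say that $N/\hbar N$ deforms to first order in the direction $u$. The following weaker statement, which resembles the $T^1$-lifting argument, is enough for us.

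\begin{proposition}\label{vanishing}
Let $\gamma$ be an arc with direction $u$. Let $N$ be a finitely generated $A_\gamma$-module without $\hbar$-torsion, such that $F=N/\hbar N$ is a coherent sheaf with proper support. Then $\lambda_{c^u,\sigma}(F)=0$ for every $\sigma\in H^0(X,\Omega_X^2)$.
\end{proposition}

\begin{proof}
Let $k$ be the order of $\gamma$, and put $B=\C[\hbar]/\hbar^k$. By \eqref{arcproduct} we have $A_\gamma/\hbar^k=A\otimes B$. The module $\FF=N/\hbar^kN$ is flat over $B$. It is an iterated extension of copies of $F$, so it is cartesian and has the same support as $F$. Thus $\FF$ is a family over $\Spec B$ with closed fibre $F$.

The module $N/\hbar^{k+1}N$ is flat, hence free, over $\C[\hbar]/\hbar^{k+1}$. Identify it with $F\otimes\C[\hbar]/\hbar^{k+1}$. An element $a\in A$ then acts by some $\rho(a)\in\End_\C(F)[\hbar]/\hbar^{k+1}$, and \eqref{arcproduct} gives
\[
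\rho(a)\rho(b)=\rho(ab)+\hbar^k\rho(c^u(a,b)).
\]
Let $\rho'$ be the derivative of $\rho$ with respect to $\hbar$, which is defined modulo $\hbar^k$. As endomorphisms of $\FF$, we obtain
\[
\rho(a)\rho'(b)-\rho'(ab)+\rho'(a)\rho(b)=k\hbar^{k-1}\rho(c^u(a,b)).
\]
So the map $a_0\otimes a_1\otimes v\mapsto a_0\,\rho'(a_1)v$ is a null-homotopy for $k\hbar^{k-1}$ times the chain map \eqref{bar} attached to $c^u$. Therefore $\hbar^{k-1}c^u_\FF=0$, and $\hbar^{k-1}\lambda_{c^u,\sigma}(\FF)=0$ in $B$. This means that the constant term of $\lambda_{c^u,\sigma}(\FF)$ vanishes. By base change, that term is $\lambda_{c^u,\sigma}(F)$.
\end{proof}

\section{Applications}\label{sec3}

We first combine the two preceding sections to prove the bound on Poisson varieties. We then specialise to symplectic and Calabi--Yau varieties, and finish with K\"ahler manifolds and spherical objects.

\subsection{Poisson and symplectic varieties.}

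\begin{proof}[Proof of Theorem~\ref{thmD}]
By Lemma~\ref{symbol}, the natural classes $\eta_i=\pm c_i$ and the forms $\sigma_j$ satisfy $\langle\eta_i(x),\sigma_j(x)\rangle=\delta_{ij}$. Let $G=\bigoplus_i\mathscr H^i(E)$. By Corollary~\ref{uniform} we can fix $m$ such that $\Lambda_F(m)$ is invertible for every non-zero descendant $F$ of $G$.

Suppose that $\dim\Ext^2(E,E)<h$. The object $E\otimes L^m$ has the same self-extensions as $E$ and satisfies the same hypotheses. Applying Propositions~\ref{arc} and~\ref{bockstein} to it, we get an arc $\gamma$ and a finitely generated $A_\gamma$-module $N$ without $\hbar$-torsion, whose reduction is a non-zero descendant of $G\otimes L^m$. In other words,
\[
N/\hbar N\cong F\otimes L^m
\]
for a non-zero descendant $F$ of $G$. Let $u\ne0$ be the direction of $\gamma$. By Proposition~\ref{vanishing},
\[
\sum_iu_i\,\lambda_{\eta_i,\sigma_j}(F\otimes L^m)=0\qquad\text{for all }j.
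\]
This contradicts the invertibility of $\Lambda_F(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The inverse $\pi$ of the symplectic form $\sigma$ satisfies $[\pi,\pi]=0$, and $\langle\pi,\sigma\rangle$ is a non-zero constant. After rescaling, Theorem~\ref{thmD} applies with $h=1$.
\end{proof}

\subsection{Varieties with vanishing first Chern class.}

\begin{lemma}\label{bochner}
Let $X$ be projective with $c_1(X)=0$ in $H^2(X,\mathbf R)$. For each $p$, the pairing
\[
H^0(X,\wedge^p\TT_X)\times H^0(X,\Omega^p_X)\to\C
\]
is perfect. The Schouten bracket of any two global polyvector fields is zero.
\end{lemma}

\begin{proof}
By Yau's theorem $X$ has a Ricci-flat K\"ahler metric. By the Bochner principle, the holomorphic sections of $\wedge^p\TT_X$ and $\Omega^p_X$ are exactly the parallel ones, see \cite{Bea}. The metric therefore gives a conjugate-linear bijection between the two spaces, and $\pi$ pairs with its image to give $|\pi|^2$. The Schouten bracket can be computed with any torsion-free connection, so it vanishes on parallel fields.
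\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{bochner}, we may apply Theorem~\ref{thmD} to dual bases of $H^0(X,\wedge^2\TT_X)$ and $H^0(X,\Omega_X^2)$. Then $h=h^{2,0}(X)=h^{0,2}(X)$. If $\ch(E)\ne0$, the class of $E$ is non-zero in the Grothendieck group of $X$, and hence in that of its support.
\end{proof}

\begin{corollary}\label{degrees}
Let $X$ be a smooth projective variety of dimension $n$ with trivial canonical bundle, and let $E\in\D(X)$ be non-zero. Then $\dim\Ext^p(E,E)\ge h^{0,p}(X)$ in each of the following cases:
\begin{enumerate}
\item $E$ is a sheaf and $p$ is arbitrary;
\item $\Hom(E,E)=\C$, $\Ext^{<0}(E,E)=0$, and either $p\le2$ or $p\ge n-2$.
\end{enumerate}
In particular, for $n\le5$ the inequality holds in all degrees for the objects in part 2.
\end{corollary}

\begin{proof}
For part 1, take dual bases of $H^0(X,\wedge^p\TT_X)$ and $H^0(X,\Omega^p_X)$, and let $\eta_i$ be the natural classes of Example~\ref{polyvector}. For large $m$ the matrix $\Lambda_E(m)$ is invertible, by Proposition~\ref{growth}. So the $\eta_i$ give linearly independent elements of $\Ext^p(E\otimes L^m,E\otimes L^m)=\Ext^p(E,E)$.

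In part 2, Serre duality reduces us to $p\le2$. The case $p=0$ is clear, and $p=2$ is Theorem~\ref{thmA}. For $p=1$, let $Y$ be an abelian variety of dimension $g$, and put $e_p=\dim\Ext^p(E,E)$. The object $E\boxtimes\OO_Y$ on $X\times Y$ has no negative self-extensions. Theorem~\ref{thmA} and the K\"unneth formula give
\[
e_2+g\,e_1+\binom g2\ \ge\ h^{0,2}(X)+g\,h^{0,1}(X)+\binom g2 .
\]
Taking $g$ large, we get $e_1\ge h^{0,1}(X)$.
\end{proof}

\subsection{K\"ahler manifolds and spherical objects.}\label{kahler}

Now let $X$ be a compact complex manifold. We use a theorem of Block \cite{Blo}, see also \cite{BSW}. It says that $\D(X)$ is equivalent to the homotopy category of pairs $(V,\mathbb D)$ of the following kind: $V$ is a graded smooth vector bundle of finite rank, and $\mathbb D$ is an operator of total degree one on $\Omega^{0,\bullet}(V)$ which satisfies the Leibniz rule for $\bar\partial$ and has square zero. The self-extensions of $(V,\mathbb D)$ are the cohomology of the elliptic complex $\g=\Omega^{0,\bullet}(\End V)$, with differential $\delta=[\mathbb D,-]$.

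\begin{lemma}\label{analytic}
Let $(X_s)$ be a holomorphic family of compact complex manifolds over a ball, with $X_0=X$. Let $E\in\D(X)$ be non-zero, with $\Ext^{-1}(E,E)=\Ext^2(E,E)=0$. For all small $s$ there is a non-zero $E_s\in\D(X_s)$ with $\Ext^{-1}(E_s,E_s)=\Ext^2(E_s,E_s)=0$.
\end{lemma}

\begin{proof}
Represent $E$ by $(V,\mathbb D)$ and fix Hermitian metrics. By ellipticity and the hypothesis, there is a constant $C$ such that
\begin{equation}\label{estimate}
\|v\|_{W^{1,2}}\le C\big(\|\delta v\|_{L^2}+\|\delta^*v\|_{L^2}\big)\qquad\text{for }v\in\g^{-1}\text{ and }v\in\g^2 .
\end{equation}
With $2C$ in place of $C$, this remains true if $\delta$ and $\delta^*$ are changed by operators $W^{1,2}\to L^2$ of small norm.

Trivialise the family smoothly, and identify the $(0,q)$-forms on $X_s$ with those on $X$ by projection. Write $\mathbb D$ as the $(0,1)$-part of a grading-preserving connection on $V$, plus an element of $\g^1$. Replacing the first term by the $(0,1)$-part on $X_s$ gives operators $\mathbb D_s$. They depend smoothly on $s$ and satisfy the Leibniz rule for $\bar\partial_s$. For $b\in\g^1$, put $\Omega(s,b)=(\mathbb D_s+b)^2\in\g^2$.

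At $(0,0)$ the function $\Omega$ vanishes, and its derivative in $b$ is $\delta$, which maps $\im\delta^*$ isomorphically onto $\im\delta$. Apply the implicit function theorem, in Sobolev spaces of high order, to the projection of $\Omega$ onto $\im\delta$. We obtain elements $b_s$, tending to $0$ with $s$, such that
\[
\delta^*b_s=0,\qquad\delta^*\Omega(s,b_s)=0 .
\]
They solve the semilinear equation $\delta\delta^*b+\delta^*\Omega(s,b)=0$, which is elliptic for small $s$. Hence they are smooth.

Let $\delta_s=[\mathbb D_s+b_s,-]$. As $s\to0$ we have $\delta_s\to\delta$ and $\delta_s^*\to\delta^*$ as operators $W^{1,2}\to L^2$. The element $\Omega(s,b_s)$ is killed by $\delta^*$, and also by $\delta_s$ because of the Bianchi identity. By the perturbed estimate \eqref{estimate}, it is zero. So $(V,\mathbb D_s+b_s)$ defines an object $E_s\in\D(X_s)$. The same estimate shows that there are no non-zero $\delta_s$-harmonic elements in degrees $-1$ and $2$, which gives the two vanishing statements.

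Suppose finally that $E_s=0$ for a sequence $s\to0$. Then $\mathrm{id}_V=\delta_sv_s$ for some $v_s\in\g^{-1}$ with $\delta_s^*v_s=0$. By the estimate, the $v_s$ are bounded in $W^{1,2}$, so $\delta v_s\to\mathrm{id}_V$ in $L^2$. Thus the $\delta$-closed element $\mathrm{id}_V$ is orthogonal to the $\delta$-harmonic elements, and is exact. This contradicts $E\ne0$.
\end{proof}

\begin{proposition}\label{kahlerbound}
Let $X$ be a compact K\"ahler manifold with trivial canonical bundle and $h^{0,2}(X)>0$. If $E\in\D(X)$ is non-zero and $\Ext^{-1}(E,E)=0$, then $\Ext^2(E,E)\ne0$.
\end{proposition}

\begin{proof}
The Kuranishi space of $X$ is smooth, by the Bogomolov--Tian--Todorov theorem. A compact K\"ahler manifold with vanishing first Chern class has arbitrarily small projective deformations \cite{Cao}. These deformations $X_s$ have $c_1(X_s)=0$ and $h^{0,2}(X_s)=h^{0,2}(X)>0$. If $\Ext^2(E,E)$ were zero, the objects $E_s$ of Lemma~\ref{analytic} would be algebraic by GAGA, and would contradict Theorem~\ref{thmA}.
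\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
In dimension $n\ge3$, a spherical object is simple and has no self-extensions in negative degrees or in degrees $1$ and $2$.

In part 1, Proposition~\ref{kahlerbound} gives $h^{0,2}(X)=0$, so $X$ is projective by Kodaira's theorem. Corollary~\ref{degrees} then gives $h^{0,1}(X)=0$. If $n\le5$, Serre duality shows that $H^p(X,\OO_X)=0$ for $0<p<n$, so $\OO_X$ is spherical.

In part 2, a compact K\"ahler symplectic manifold has trivial canonical bundle and $h^{0,2}>0$, so part 1 applies. The quasi-projective case follows from Theorem~\ref{thmB}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abu} R.~Abuaf, \emph{Homological units}, Int. Math. Res. Not. (2017), 6943--6960.

\bibitem{Abu2} R.~Abuaf, \emph{Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers}, arXiv:2609.08917.

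\bibitem{Bea} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{Bec} T.~Beckmann, \emph{Atomic objects on hyper-K\"ahler manifolds}, J. Algebraic Geom. \textbf{34} (2025); arXiv:2202.01184.

\bibitem{BSW} J.-M.~Bismut, S.~Shen and Z.~Wei, \emph{Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. \textbf{347}, Birkh\"auser, 2023.

\bibitem{Blo} J.~Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, in: A celebration of the mathematical legacy of Raoul Bott, CRM Proc. Lecture Notes \textbf{50}, Amer. Math. Soc., 2010, 311--339.

\bibitem{BF} R.-O.~Buchweitz and H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. \textbf{137} (2003), 135--210.

\bibitem{Cao} J.~Cao, \emph{On the approximation of K\"ahler manifolds by algebraic varieties}, Math. Ann. \textbf{363} (2015), 393--422.

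\bibitem{GS} M.~Gerstenhaber and S.~D.~Schack, \emph{On the deformation of algebra morphisms and diagrams}, Trans. Amer. Math. Soc. \textbf{279} (1983), 1--50.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie}, Publ. Math. IH\'ES \textbf{17} (1963).

\bibitem{Har} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

\bibitem{HMS} D.~Huybrechts, E.~Macr\`i and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008), 134--162.

\bibitem{HN} D.~Huybrechts and M.~Nieper-Wisskirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. \textbf{267} (2011), 939--963.

\bibitem{HT} D.~Huybrechts and R.~Thomas, \emph{$\mathbb P$-objects and autoequivalences of derived categories}, Math. Res. Lett. \textbf{13} (2006), 87--98.

\bibitem{Kon} M.~Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. \textbf{56} (2001), 271--294.

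\bibitem{Mla} B.~Mladenov, \emph{Formality of differential graded algebras and complex Lagrangian submanifolds}, Selecta Math. (N.S.) \textbf{30} (2024).

\bibitem{Rit} A.~F.~Ritter, \emph{Deformations of symplectic cohomology and exact Lagrangians in ALE spaces}, Geom. Funct. Anal. \textbf{20} (2010), 779--816.

\bibitem{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem{Yek} A.~Yekutieli, \emph{Twisted deformation quantization of algebraic varieties}, Adv. Math. \textbf{268} (2015), 241--305; arXiv:0905.0488.

\end{thebibliography}

\end{document}
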